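\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\tX}{\widetilde X}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}

\title{The sharp remainder in Weyl's law\\ for Liouville quantum gravity}
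\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
How closely does the spectrum of Liouville quantum gravity follow its Weyl law? Berestycki and Wong showed that the eigenvalue counting function satisfies $N(\lambda)/\lambda\to c_\gamma\mu(D)$ in probability. We prove that this holds almost surely, with a power saving, for every $\gamma\in(0,2)$ and every bounded simply connected domain.

If the boundary has dimension less than $1+\gamma^2/4$, we determine the remainder. It has order $\sqrt\lambda$, and it satisfies a functional central limit theorem and a law of the iterated logarithm. The limiting variance is a strictly positive multiple of the Liouville area. In particular, the conjectured analogue of P\'olya's inequality fails almost surely.
\end{abstract}

\tableofcontents

\section{Problem setting and results}

\subsection{The remainder in Weyl's law}

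Fix $\gamma\in(0,2)$ and a bounded simply connected domain $D\subset\R^2$. Let $h$ be the zero-boundary Gaussian free field (GFF) on $D$. Its covariance is the Green function, normalised so that $G_D(x,y)=-\log|x-y|+\log R(x;D)+o(1)$ as $y\to x$, where $R$ is the conformal radius. The area measure of Liouville quantum gravity (LQG) is
\[
\mu(dx)=\mu_h(dx)=\lim_{\eps\to0}\eps^{\gamma^2/2}e^{\gamma h_\eps(x)}dx .
\]
Liouville Brownian motion \cite{Ber15,GRV}, killed on leaving $D$, has a discrete spectrum $0<\lambda_1\le\lambda_2\le\cdots$ \cite{AK}. These are the eigenvalues in $L^2(\mu)$ of the form $\cE(u)=\frac12\int|\nabla u|^2dx$ on $H^1_0(D)$. Let $N_D(\lambda)=\#\{j:\lambda_j\le\lambda\}$. The main theorem of Berestycki and Wong \cite{BW} is that
\begin{equation}\label{eq:BW}
\frac{N_D(\lambda)}{\lambda}\longrightarrow c_\gamma\mu(D)\quad\text{in probability},\qquad c_\gamma=\frac1{\pi(2-\gamma^2/2)} .
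\end{equation}
This paper is about the remainder
\[
X_D(\lambda)=N_D(\lambda)-c_\gamma\mu(D)\lambda .
\]
The shape of $D$ enters through the inner dimension of its boundary,
\[
d_D=\inf\Big\{t:\int_D\dist(x,\partial D)^{t-2}dx<\infty\Big\}\in[1,2].
\]
This is at most the upper Minkowski dimension of $\partial D$, and it equals $1$ if $\partial D$ is a rectifiable curve. Our first result has the same hypotheses as \eqref{eq:BW}.

\begin{theo}\label{T:as}
Almost surely, for every $\eps>0$, as $\lambda\to\infty$,
\[
N_D(\lambda)=c_\gamma\mu(D)\lambda+O(\lambda^{\theta+\eps}),\qquad \theta=\max\Big(\frac12,\frac{d_D}{2+\gamma^2/2}\Big)<1 .
\]
\end{theo}

The exponent $1/2$ is optimal, and at that order the remainder is conditionally Gaussian.

\begin{theo}\label{T:clt}
There is a continuous centred stationary Gaussian process $\Xi$, whose law depends only on $\gamma$ and whose variance $\sigma_\gamma^2$ is strictly positive, with the following property. If $d_D<1+\gamma^2/4$, then for every $T>0$,
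\[
\bigg(h,\Big(\frac{X_D(\lambda e^t)}{\sqrt{\lambda e^t}}\Big)_{t\in[0,T]}\bigg)\xrightarrow[\lambda\to\infty]{d}\Big(h,\big(\sqrt{\mu(D)}\,\Xi(t)\big)_{t\in[0,T]}\Big),
\]
where $\Xi$ is independent of $h$ and paths carry the Skorokhod topology. In particular, $X_D(\lambda)/\sqrt{\mu(D)\lambda}$ converges in law to $\mathcal N(0,\sigma_\gamma^2)$.
\end{theo}

The last theorem gives the exact almost sure size of the remainder.

\begin{theo}\label{T:lil}
If $d_D<1+\gamma^2/4$, then almost surely
\[
\limsup_{\lambda\to\infty}\frac{X_D(\lambda)}{\sqrt{2\lambda\log\log\lambda}}
=-\liminf_{\lambda\to\infty}\frac{X_D(\lambda)}{\sqrt{2\lambda\log\log\lambda}}=\sigma_\gamma\sqrt{\mu(D)} .
\]
\end{theo}

\subsection{Consequences and questions}

\paragraph{P\'olya's conjecture.} Conjecture 3 of \cite{BW} states that almost surely $N_D(\lambda)\le c_\gamma\mu(D)\lambda$ for all $\lambda$. Theorem \ref{T:lil} disproves it for every $\gamma\in(0,2)$. On a disc or a square, for example, the inequality almost surely fails for an unbounded set of $\lambda$. By Theorem \ref{T:clt}, the probability that it fails at a given $\lambda$ tends to $1/2$.

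\paragraph{The second term.} The order of $X_D$, and whether it reveals the perimeter, are raised as questions in \cite[Section 1.2]{BW}, where simulations also suggest Gaussian fluctuations. When $d_D<1+\gamma^2/4$, the order is $\sqrt\lambda$, as for a smooth Euclidean domain. However, this term comes from the bulk, and the perimeter does not appear in it.

\paragraph{Heat trace.} Integrating Theorem \ref{T:as} gives $\sum_je^{-t\lambda_j}=c_\gamma\mu(D)/t+O(t^{-\theta-\eps})$ almost surely as $t\to0$.

\paragraph{What remains open.} For $d_D\ge1+\gamma^2/4$ we prove only the upper bound of Theorem \ref{T:as}, and we do not show that it is attained. The constant $\sigma_\gamma^2$ is given by a convergent integral, see \eqref{eq:rho}, which we have not evaluated.

\subsection{Previous work and our approach}

\paragraph{Existing results for LQG.} The proof of \eqref{eq:BW} in \cite{BW} combines heat trace asymptotics with a Tauberian theorem, and gives no rate; see \cite{Ber25} for a survey. The closest later work is by Berestycki and Klein \cite{BK}. For the whole-plane GFF restricted to a domain, they show that the second term of the \emph{expected} heat trace is $-t^{-1+\Delta+o(1)}$, where $\Delta$ is the KPZ exponent of the boundary. They leave the almost sure behaviour open. Simplicity of the spectrum is studied in \cite{Cai}. Wong \cite{Won} proved that the spectrum is not discrete when $\gamma=2$, so the range of $\gamma$ above cannot be extended. We know of no earlier almost sure Weyl law, power saving or fluctuation theorem for $N_D$.

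\paragraph{Existing methods for fractals and random operators.} On random recursive fractals, Hambly \cite{Ham} obtained Weyl laws by writing the counting function as a sum over a tree and applying renewal theory. Charmoy, Croydon and Hambly \cite{CCH} added central limit theorems. Our proof follows the same outline. As explained in \cite[Section 1.4]{BW}, there are two obstacles in LQG: the effect of cutting the domain is not under control, and the scales are not independent. For the first, we use the $L^p$ theory of the spectral shift function, due to Combes, Hislop and Nakamura \cite{CHN} and developed in \cite{HS,HKNSV}. We combine it with local polynomial approximation in the manner of Birman and Solomyak \cite{BS}, and with an averaging argument that goes back to Wegner \cite{Weg}.

\paragraph{Main idea.} Cut a square $S$ into four and impose Dirichlet conditions on the cut. Let $\xi_S(\lambda)\ge0$ be the number of eigenvalues below $\lambda$ that are lost. The counting function of a square is the sum of $\xi_S$ over all its dyadic subsquares. We show that $\xi_S$ is at most of order $(\lambda\mu(S))^b$ for some $b<1/2$. This strict inequality reflects the KPZ relation for a line, and it makes squares of mass about $1/\lambda$ dominate the variance. There are about $\lambda\mu(D)$ such squares, which explains the order $\sqrt{\lambda\mu(D)}$.

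Given the field on a grid, the squares of the grid are independent, but each carries a random harmonic function. A Cameron--Martin shift replaces this function by a constant at an affordable cost. What remains is a renewal sum, which we evaluate by Mellin transform. The dyadic grid produces spurious poles, and we remove them by comparison with a triadic grid. The argument does not use \eqref{eq:BW}, and it recovers $c_\gamma$ from Krein's trace formula.

\subsection{Outline of the paper}

Section \ref{S:prelim} contains the spectral shift estimate and the main lemma. Theorem \ref{T:as} is proved in Section \ref{S:as}, and Theorems \ref{T:clt} and \ref{T:lil} in Section \ref{S:fluct}.

\paragraph{Notation.} Constants $C<\infty$ and $c,\delta>0$ may change from line to line. Squares are open and parallel to the axes. A square $S$ has centre $x_S$ and side $\ell_S$, and $B_S=B(x_S,8\ell_S)$. Its $4^n$ subsquares of generation $n$ form the set $\cD_n(S)$. We put $S_0=(-\frac12,\frac12)^2$, $\cD_n=\cD_n(S_0)$ and $\BB=B(0,8)$. The Whitney squares $\cW(V)$ of a bounded open set $V$ are the maximal dyadic squares $S$ with $B(x_S,16\ell_S)\subset V$. They satisfy $16\ell_S\le\dist(x_S,\partial V)\le33\ell_S$.

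\section{Preliminaries}\label{S:prelim}

\subsection{Exponents and standard facts}

Put
\[
\alpha=2+\frac{\gamma^2}2,\qquad \zeta(r)=\alpha r-\frac{\gamma^2r^2}2=2+\frac{\gamma^2}2(r-1)\Big(\frac4{\gamma^2}-r\Big).
\]
Both $\zeta(\frac12)=1+\frac{\gamma^2}8$ and $\zeta(\frac4{3\gamma^2})=\frac23+\frac{16}{9\gamma^2}$ exceed $1$. We fix $q$ slightly below $\min(\frac12,\frac4{3\gamma^2})$, so that
\begin{equation}\label{eq:q}
\tfrac13<q<\tfrac12,\qquad \gamma^2q^2<\tfrac23,\qquad \zeta>1\text{ on }[q,3q],\qquad \zeta>2\text{ on }(1,3q].
\end{equation}

Call a finite measure $\nu$ \emph{admissible} if $\nu(B(x,r))\le Cr^\delta$ for all $x,r$, and $\nu$ does not charge horizontal or vertical lines with a rational coordinate. We use the following standard facts \cite{BP}. The Liouville measure is almost surely admissible and has full support. Its mean density is $R(x;D)^{\gamma^2/2}$, and the mass of a compact set has finite moments of every order $r\in(0,4/\gamma^2)$. We have $\mu_{h+f}=e^{\gamma f}\mu_h$ for continuous $f$, and $\mu_h(x+\ell A)=\ell^\alpha\mu_{h(x+\ell\,\cdot)}(A)$.

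For an open set $U$, let $\cF_U$ be the $\sigma$-field generated by the field \emph{outside} $U$. The Markov property says that on $U$ the field is the sum of an $\cF_U$-measurable harmonic function and independent zero-boundary GFFs on the components of $U$.

\subsection{Estimates for the spectral shift}

In this subsection $\mu$ is any admissible measure on a bounded open set $U$. The identity on $C_c^\infty(U)$ extends to a compact map $I_U:(H^1_0(U),\cE)\to L^2(\mu)$, and $I_UI_U^*$ is the Hilbert--Schmidt operator with kernel $G_U/\pi$. Let $N_U(\lambda)$ be the number of its eigenvalues in $[1/\lambda,\infty)$. For a square $S$ and a function $F$ on $(0,\infty)$, define
\[
\mu^*(S)=\sum_{n\ge0}\max_{S'\in\cD_n(S)}\mu(S'),\qquad [F]_{P,b}=\Big(\int_0^\infty|\lambda^{-b}F(\lambda)|^P\frac{d\lambda}\lambda\Big)^{1/P}.
\]

\begin{prop}\label{P:shift}
Let $U$ be bounded and simply connected, and let $V\subset U$ be a disjoint union of squares with $\mu(U\setminus V)=0$. Let $\beta\in(0,1)$, and suppose that
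\[
M=\Big(\sum_{S\in\cW(V)}w_S^\beta\Big)^{1/\beta}<\infty,\qquad\text{where } w_S=\mu^*(S)\log\frac{\diam U}{\ell_S}.
\]
Then for all $b>\beta$ and $P\in[1,\infty)$,
\begin{equation}\label{eq:shift}
[N_U-N_V]_{P,b}\le C(\beta,b,P)\,M^b .
\end{equation}
Moreover, with $R(x;V)$ the conformal radius of the component containing $x$,
\begin{equation}\label{eq:krein}
\int_0^\infty(N_U-N_V)(\lambda)\frac{d\lambda}{\lambda^2}=\frac1\pi\int_V\log\frac{R(x;U)}{R(x;V)}\,\mu(dx).
\end{equation}
\end{prop}

\begin{proof}
Rescaling $\mu$, we may assume that $M=1$. Then $w_S\le1$ and $\mu(U)\le1$. Let $A=I_VI_V^*$, and let $J$ be the restriction of $I_U$ to the orthogonal complement of $H_0^1(V)$. This complement consists of the functions that are harmonic in $V$. We have $I_UI_U^*=A+JJ^*$, and $JJ^*$ has kernel $(G_U-G_V)/\pi$. Hence
\begin{equation}\label{eq:HS}
\|1_EJ\|_{\rm HS}^2=\frac1\pi\int_E\log\frac{R(x;U)}{R(x;V)}\,\mu(dx),\qquad\text{and so}\quad \|1_SJ\|_{\rm HS}^2\le w_S .
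\end{equation}
Thus $JJ^*$ is trace class and $\|J\|\le1$. Krein's formula \cite{BY} states that the trace of a trace class perturbation is the integral of its spectral shift function. Here that function is $\tau\mapsto(N_U-N_V)(1/\tau)$ on $(0,\infty)$, which gives \eqref{eq:krein}.

For \eqref{eq:shift}, write $\cR(n,\eps)$ for the set of operators that are the sum of one of rank at most $n$ and one of norm at most $\eps$. Under composition, the ranks $n$ add and the norms $\eps$ multiply. Fix an integer $k\ge bP$ and $\beta'\in(\beta,b)$. For $t\in(0,1]$, call $S\in\cW(V)$ \emph{heavy} if $w_S>t$. There are at most $t^{-\beta}$ heavy squares. Let $F$ be their union.

\medskip\noindent\textbf{Step (i): light squares.}
Let $2S$ be the concentric square of side $2\ell_S$. For $x\in S$ we have $\int_SG_{2S}(x,y)\mu(dy)\le C\mu^*(S)$. Schur's test and a smooth cutoff then give
\[
\int_Su^2d\mu\le C\mu^*(S)\int_{2S}\big(|\nabla u|^2+\ell_S^{-2}u^2\big)dx,\qquad u\in C_c^\infty(V).
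\]
Sum this over the squares that are not heavy. The squares $2S$ have bounded overlap, and Hardy's inequality $\int u^2\dist(\cdot,\partial V)^{-2}\le C\cE(u)$ holds on each component of $V$. Therefore $\|1_{F^c}A1_{F^c}\|\le Ct$. The case $t=1$ shows that $\|A\|\le C$. Also $\|1_{F^c}J\|_{\rm HS}^2\le t^{1-\beta}$ by \eqref{eq:HS}, so $1_{F^c}J\in\cR(t^{-\beta},t^{1/2})$.

\medskip\noindent\textbf{Step (ii): heavy squares.}
For $0\le i\le k$, let $F_i\supset F$ be the union of the discs $B(x_S,(1+i/k)\ell_S)$ over heavy $S$. Let $i\ge1$, and suppose that $u$ is harmonic in $F_i$ and vanishes to order $L\ge1$ at each heavy centre. This amounts to at most $2Lt^{-\beta}$ linear conditions. The power series of $u$ in each disc gives $\sup_{F_{i-1}}u^2\le Ce^{-cL}\cE(u)$.

This applies to $u=I_V^*(1_{F_i^c}f)$, which is harmonic in $F_i$ and has $\cE(u)\le C\|f\|^2$. With larger discs, it also applies to functions harmonic in $V$. Taking $L=\lceil C\log(e/t)\rceil$, we get
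\begin{equation}\label{eq:heavy}
1_{F_{i-1}}A1_{F_i^c}\in\cR(Ct^{-\beta'},t^k)\quad(1\le i\le k),\qquad 1_{F_k}J\in\cR(Ct^{-\beta'},t^k).
\end{equation}

\medskip\noindent\textbf{Step (iii): powers.}
Let $0\le a<k$. By \eqref{eq:heavy}, the operator $A^aJ$ differs from
\[
(1_{F_{k-a}^c}A1_{F_{k-a+1}^c})\cdots(1_{F_{k-1}^c}A1_{F_k^c})\,1_{F_k^c}J
\]
by an element of $\cR(Ct^{-\beta'},Ct^k)$. With Step (i), this shows that $A^aJ\in\cR(Ct^{-\beta'},Ct^{a+1/2})$. Each word in the expansion of $K=(A+JJ^*)^k-A^k$ is a product of such operators and their adjoints, and the exponents $a+\frac12$ add up to $k$. So $K\in\cR(Ct^{-\beta'},Ct^k)$ for every $t\le1$. The singular values of $K$ therefore satisfy $s_j\le Cj^{-k/\beta'}$.

\medskip\noindent\textbf{Step (iv): rank one perturbations.}
As in \cite{CHN}, add the terms of the spectral decomposition of $K$ to $A^k$ one at a time. By interlacing, the $j$-th term changes the number of eigenvalues in $[\tau,\infty)$ by at most $1$. By Krein's formula, it does so only for $\tau>0$ in a set of length at most $s_j$. Put $\tau=\lambda^{-k}$. Since $bP\le k$, the $P$-th power of the $[\cdot]_{P,b}$ norm of this change is at most
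\[
\frac1k\int_0^{s_j}\tau^{bP/k-1}d\tau=Cs_j^{bP/k}.
\]
The changes sum to $N_U-N_V$ almost everywhere. Hence $[N_U-N_V]_{P,b}\le C\sum_jj^{-b/\beta'}\le C$.
\end{proof}

\subsection{Local functionals}

For a harmonic function $g$ on $\BB$, let $\PP_g$ be the law of $g$ plus a zero-boundary GFF on $\BB$, and let $\|g\|=\sup_{B(0,6)}|g|$. We write
\[
A\lesssim A'\quad\text{if}\quad A\le Ce^{C\|g\|}A',
\]
with $C$ independent of $g$, of $\lambda$ and of the squares involved. There is a centred Gaussian harmonic function $Y$ on $\BB$, with $Y(0)=0$, such that the mixture $\PP_*=\E[\PP_Y]$ has covariance $\log(8/|x-y|)$ \cite[Section 2.4]{BW}. Since $\|Y\|$ has all exponential moments, moment bounds stated with $\lesssim$ also hold under $\PP_*$. Comparing covariances shows that under $\PP_*$, for $|x|\le1$ and $\ell\le1$,
\begin{equation}\label{eq:exact}
h(x+\ell\,\cdot)\overset d=h+\sqrt{\log(1/\ell)}\,Z\quad\text{on }B(0,1),
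\end{equation}
where $Z$ is an independent standard Gaussian.

A \emph{local functional} is a measurable function $F(\lambda)=F(\lambda;h)$ of $\lambda>0$ and $h|_{B(0,1)}$ such that $F(\lambda;h+c)=F(\lambda e^{\gamma c};h)$ for constants $c$. We transport it to a square $S$ by
\[
F_S(\lambda)=F\big(\lambda\ell_S^\alpha;h(x_S+\ell_S\,\cdot)\big).
\]
For example, $N_{S_0}(\lambda)$ and $\lambda\mu(S_0)$ are transported to $N_S(\lambda)$ and $\lambda\mu(S)$. If $F$ is local, then so is $\lambda^b[F]_{P,b}$. So is $\E_g[F\mid\cF_{S_0}]$, which is computed by integrating out the zero-boundary field in $S_0$ and does not depend on $g$. For $p\ge1$ and $b>0$ we define two classes:
\begin{align*}
F\in\cC(p,b)\ &\text{ if }\ \|F(\lambda)\|_{L^p(\PP_g)}\lesssim\lambda^b\text{ for all }\lambda>0\text{ and all }g;\\
F\in\cC^+(p,b)\ &\text{ if }\ \lambda^b[F]_{P,b}\in\cC(p,b)\text{ for every }P\in[1,\infty).
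\end{align*}
The next lemma turns averages over $\lambda$ into bounds at a fixed $\lambda$.

\begin{lem}\label{L:avg}
We have $\cC^+(p,b)\subset\cC(p,b)$. If $F\in\cC(1,1)$ is non-negative, then $|\E_gF(\lambda')-\E_gF(\lambda)|\lesssim|\lambda'-\lambda|$.
\end{lem}

\begin{proof}
Fix $\varphi\in C_c^\infty(\BB)$ equal to $1$ on $B(0,1)$. Write $h=h'+Z\varphi$, where $Z$ is a non-degenerate centred Gaussian independent of $h'$. Then $F(\lambda;h)=F(\lambda e^{\gamma Z};h')$. Let $\varrho$ be the density of $\gamma Z$. Since $e^{pby}\varrho(y)$ is bounded and $\E e^{\gamma pbZ}\ge1$,
\[
\E_g|F(\lambda)|^p\le C\lambda^{pb}\,\E_g[F(\cdot\,;h')]_{p,b}^p\le C\lambda^{pb}\,\E_g[F(\cdot\,;h)]_{p,b}^p .
\]
For the second claim, $\psi(s)=\E_gF(e^s)$ is the convolution of $\varrho$ with a non-negative function. Since $|\varrho'(y)|\le C(\varrho(y-1)+\varrho(y+1))$, we get $|\psi'(s)|\le C(\psi(s-1)+\psi(s+1))\lesssim e^s$.
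\end{proof}

Let $g_S$ be the harmonic part of the field in $B_S$, and put
\[
a_S=\ell_S^\alpha e^{\gamma g_S(x_S)},\qquad\omega_S=\sup_{B(x_S,6\ell_S)}|g_S-g_S(x_S)| .
\]
By the Markov property, every $F\in\cC(p,b)$ satisfies
\begin{equation}\label{eq:cond}
\E\big[|F_S(\lambda)|^p\mid\cF_{B_S}\big]^{1/p}\le C(\lambda a_S)^be^{C\omega_S}.
\end{equation}
This holds under $\PP_g$ if $B_S\subset\BB$, and for the field on $D$ if $B_S\subset D$.

\begin{lem}\label{L:scale}
Fix $r,K>0$.
\begin{enumerate}
\item[(i)] If $B_S\subset B(0,5)$, then $\E_g[a_S^re^{K\omega_S}]\lesssim\ell_S^{\zeta(r)}$.
\item[(ii)] For the field on $D$, if $W\in\cW(D)$ and $S\in\cD_n(W)$, then $\E[a_S^re^{K\omega_S}]\le C\ell_W^{\alpha r}2^{-n\zeta(r)}$.
\item[(iii)] Let $\Gamma$ be a finite union of segments, and let $\cL_n=\{S\in\cD_n:\dist(x_S,\Gamma)\le33\ell_S\}$. If $b\ge q$, $1\le p\le3q/b$ and $F\in\cC(p,b)$, then
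\[
\Big\|\sum_{S\in\cL_n}\big(|F_S(\lambda)|+(\lambda a_S)^be^{K\omega_S}\big)\Big\|_{L^p(\PP_g)}\lesssim\lambda^b2^{-\delta n}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
Adding $g$ changes $a_S$ and $e^{\omega_S}$ by factors of at most $e^{C\|g\|}$. So in (i) and (ii) we may take a zero-boundary field on $U=\BB$ or $U=D$. The covariance of $g_S$ is $G_U-G_{B_S}$. By Koebe's theorem and Harnack's inequality, it equals $\log(\dist(x_S,\partial U)/\ell_S)+O(1)$ on $B(x_S,7\ell_S)^2$. This gives the stated bounds for $\E a_S^r$. It also shows that $g_S-g_S(x_S)$ has bounded variance on $B(x_S,7\ell_S)$, and bounded mean there once the law is tilted by $a_S^r$. By the mean value property, $\omega_S$ is at most $C$ times the average of $|g_S-g_S(x_S)|$ over this disc. Jensen's inequality then bounds the tilted expectation of $e^{K\omega_S}$. This proves (i) and (ii).

In (iii) we may assume $n\ge1$. Split $\cL_n$ into a bounded number of classes, in each of which the discs $B_S$ are disjoint, and work with one class. Condition on the field outside these discs, and apply Minkowski's inequality and \eqref{eq:cond}. Since $\sum y_S^{b/q}\le(\sum y_S)^{b/q}$ for $y_S\ge0$, and $pb/q\le3$, it suffices to prove that for every $K$,
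\begin{equation}\label{eq:three}
\E_0\Big(\sum_Sa_S^qe^{K\omega_S}\Big)^3\le C2^{3n(1-\zeta(q))}.
\end{equation}
Take three squares $S_1,S_2,S_3$ of the class, and let $d_{ij}=|x_{S_i}-x_{S_j}|\vee2^{-n}$. On the discs of radius $7\cdot2^{-n}$, the covariance of $g_{S_i}$ and $g_{S_j}$ is $-\log d_{ij}+O(1)$. Tilting as before, and then using the inequality between geometric and arithmetic means, we get
\[
\E_0\prod_{i=1}^3a_{S_i}^qe^{K\omega_{S_i}}\le C2^{-3n\zeta(q)}\prod_{i<j}d_{ij}^{-\gamma^2q^2}\le C2^{-3n\zeta(q)}\sum_{i=1}^3\prod_{j\ne i}d_{ij}^{-3\gamma^2q^2/2}.
\]
The squares lie along segments and $3\gamma^2q^2/2<1$. So the sum over all triples of the last factor is $O(2^{3n})$, which gives \eqref{eq:three}.
\end{proof}

Our basic local functional is the spectral shift
\[
\xi(\lambda)=N_{S_0}(\lambda)-\sum_{S\in\cD_1}N_S(\lambda)\ge0 .
\]
Let $\xi'$ be its analogue for the division of $S_0$ into nine equal squares. For fixed $\lambda$, admissibility implies that $N_S(\lambda)=0$ for all sufficiently small $S$. Hence
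\begin{equation}\label{eq:tree}
N_{S_0}=\sum_{n\ge0}\sum_{S\in\cD_n}\xi_S .
\end{equation}

\begin{lem}\label{L:xi}
We have $\E_g\mu^*(S_0)^{3q}\lesssim1$. If $b>q$ and $1\le p\le3q/b$, then $\xi,\xi'\in\cC^+(p,b)$.
\end{lem}

\begin{proof}
Since $\lambda\mu(S_0)\in\cC(3q,1)$, Lemma \ref{L:scale}(i) gives $\E_g\max_{S\in\cD_n}\mu(S)^{3q}\lesssim2^{n(2-\zeta(3q))}$. This decays geometrically, which proves the first claim. Thus $(\lambda\mu^*(S_0))^q\in\cC(3,q)$.

Apply Proposition \ref{P:shift} with $U=S_0$, $\beta=q$, and $V$ the union of the four or nine squares. With $\Gamma=\partial V$ we have $M^q\le C\sum_nn\sum_{S\in\cL_n}\mu^*(S)^q$. So $\E_gM^{3q}\lesssim1$ by Lemma \ref{L:scale}(iii), and \eqref{eq:shift} gives the second claim.
\end{proof}

\subsection{Main lemma}

\begin{lem}\label{L:main}
Let $I\subset(q,3q)$ be an open interval containing $1$. Let $F$ be a local functional such that for each $b\in I$ there is $p>1$ with $F\in\cC(p,b)$. Define
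\[
c(F)=\frac{8^{-\gamma^2/2}}{(2-\gamma^2/2)\log2}\int_0^\infty\E_*F(\lambda)\frac{d\lambda}{\lambda^2},\qquad
F^\Sigma(\lambda)=\sum_{n\ge0}\sum_{S\in\cD_n}F_S(\lambda)-c(F)\lambda\mu(S_0).
\]
There is $b_0\in[q,1)$, depending only on $\gamma$ and $I$, such that
\begin{equation}\label{eq:main}
|\E_gF^\Sigma(\lambda)|\lesssim\lambda^b\qquad\text{for every }b\in(b_0,1].
\end{equation}
Further, let $\cL=\bigcup_n\cL_n$ for $\Gamma=\partial S_0$. For any $b',b''\in(b_0,1]$,
\begin{equation}\label{eq:maincond}
\big|\E_g[F^\Sigma(\lambda)\mid\cF_{S_0}]\big|\le\E_g\Big[\sum_{S\in\cL}\Big(|F_S(\lambda)|+Ce^{C\omega_S}\min_{b\in\{b',b''\}}(\lambda a_S)^b\Big)\Bigm|\cF_{S_0}\Big].
\end{equation}
The constants depend on $F$ only through the bounds in the hypothesis. For $F=\xi$ we may take $b_0=q$, and $c(\xi)=c_\gamma$.
\end{lem}

\begin{proof}
Take $r\in I$ with $r>1$. By \eqref{eq:cond} and Lemma \ref{L:scale}(i),
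\[
\sum_n\sum_{S\in\cD_n}\E_g|F_S(\lambda)|\lesssim\lambda^r\sum_n2^{n(2-\zeta(r))}\lesssim\lambda^r .
\]
So $F^\Sigma$ is well defined, and \eqref{eq:main} holds for $b=1$ when $\lambda\le1$. It therefore suffices to prove \eqref{eq:main} for $b<1$. Fix such a $b\in I$. Since $\zeta(b)>1$, we may choose $p>1$ with $F\in\cC(p,b)$ and $\zeta(pb)>p$.

\medskip\noindent\textbf{Step (i): freezing the harmonic part.}
Let $S$ be any square containing $0$, of side $\ell\le1/2$. We claim that
\begin{equation}\label{eq:freeze}
\big|\E_gF_S(\lambda)-\E_*F_S(\lambda e^{\gamma g(0)})\big|\lesssim\lambda^b\ell^{1+\zeta(pb)/p}.
\end{equation}
We may assume that $g(0)=0$. By Lemma \ref{L:scale}(i), $\|F_S(\lambda)\|_p\lesssim\lambda^b\ell^{\zeta(pb)/p}$ under both $\PP_g$ and $\PP_0$. The variable $F_S$ depends only on the field in $B(0,2\ell)$. On that disc, $g$ agrees with a function in $C_c^\infty(B(0,3\ell))$ of Dirichlet norm at most $C\ell\|g\|$. If $\ell\|g\|\le1$, the Cameron--Martin formula and H\"older's inequality give
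\[
|\E_gF_S-\E_0F_S|\le C\ell\|g\|\,\|F_S\|_{L^p(\PP_0)}.
\]
If $\ell\|g\|>1$, the left side is at most $\ell\|g\|(\E_g|F_S|+\E_0|F_S|)$. This proves \eqref{eq:freeze} with $\E_0$ in place of $\E_*$. Averaging that bound over $g=Y$ compares $\E_0$ with $\E_*$, and \eqref{eq:freeze} follows.

\medskip\noindent\textbf{Step (ii): reduction to a renewal sum.}
By \eqref{eq:exact}, $\phi_n(\lambda)=\E_*F_S(\lambda)$ is the same for all squares of side $2^{-n}$ centred in $B(0,1)$. Put $\Psi=\sum_{n\ge1}4^n\phi_n$. For almost every $x\in S_0$, let $S_n(x)\in\cD_n$ be the square containing $x$. Given $\cF_{B(x,4)}$, the field $h(x+\cdot/2)$ has law $\PP_{g_x}$ for a random harmonic function $g_x$, and $\E_ge^{K\|g_x\|}\lesssim1$ for every $K$. Let $a_x=2^{-\alpha}e^{\gamma g_x(0)}$.

For $n\ge2$, apply \eqref{eq:freeze} to $g_x$ and the square $2(S_n(x)-x)$. The errors remain summable after multiplication by $4^n$, because $1+\zeta(pb)/p>2$. The terms $n=0,1$ are $\lesssim\lambda^b$. Therefore
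\begin{equation}\label{eq:reduce}
\Big|\sum_{n\ge0}4^n\E_gF_{S_n(x)}(\lambda)-4\E_g\Psi(\lambda a_x)\Big|\lesssim\lambda^b .
\end{equation}
The integral over $x\in S_0$ of the first term is $\E_g\sum_SF_S(\lambda)$. The mean density of $\mu$ at $x$ is $4^{\gamma^2/2}\E_ge^{\gamma g_x(0)}=4\cdot8^{\gamma^2/2}\E_ga_x$. So \eqref{eq:main} will follow from
\begin{equation}\label{eq:renewal}
|\Psi(\lambda)-8^{\gamma^2/2}c(F)\lambda|\le C\lambda^b\qquad(\lambda>0).
\end{equation}

\medskip\noindent\textbf{Step (iii): Mellin inversion.}
The transform $\hat\phi(w)=\int_0^\infty\phi_0(\lambda)\lambda^{-w-1}d\lambda$ is analytic for $\Re w\in I$ and bounded on closed substrips. By \eqref{eq:exact}, the transform of $\phi_n$ is $2^{-n\zeta(w)}\hat\phi(w)$. Since $\Re\zeta(r+it)=\zeta(r)+\gamma^2t^2/2$, we may invert and sum to get
\[
\Psi(\lambda)=\frac1{2\pi i}\int_{\Re w=r}\frac{\hat\phi(w)\lambda^w}{2^{\zeta(w)-2}-1}\,dw .
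\]
The integrand has Gaussian decay in $\Im w$. The denominator has finitely many zeros with $q\le\Re w\le r$, and $w=1$ is the only one with $\Re w\ge1$. If $b$ is close enough to $1$, moving the contour to $\Re w=b$ crosses only this pole. Its residue is $\hat\phi(1)\lambda/(\zeta'(1)\log2)$, and $\zeta'(1)=2-\gamma^2/2$. This proves \eqref{eq:renewal}, and hence \eqref{eq:main}.

\medskip\noindent\textbf{Step (iv): the case $F=\xi$.}
By Lemmas \ref{L:avg} and \ref{L:xi}, we may take $I=(q,3q)$. Let $\hat\psi$ and $\hat N$ be the Mellin transforms of $\E_*\xi'$ and $\E_*N_{S_0}$. The first is analytic for $\Re w\in I$. By \eqref{eq:tree}, the second converges for $1<\Re w<3q$. There \eqref{eq:exact} gives $\hat\phi=(1-2^{2-\zeta})\hat N$ and $\hat\psi=(1-3^{2-\zeta})\hat N$. By analytic continuation,
\[
(1-3^{2-\zeta(w)})\,\hat\phi(w)=(1-2^{2-\zeta(w)})\,\hat\psi(w)\qquad(\Re w\in I).
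\]
Let $w\ne1$ be a zero of $2^{\zeta-2}-1$ in this strip. It is simple, because $\Re w<1$ implies $\zeta'(w)\ne0$. Also $\zeta(w)-2$ is a non-zero integer multiple of $2\pi i/\log2$. Since $\log3/\log2$ is irrational, $3^{2-\zeta(w)}\ne1$, and so $\hat\phi(w)=0$. Thus $w=1$ is the only pole, and \eqref{eq:renewal} holds for all $b\in(q,1)$.

Let $V$ be the union of the squares in $\cD_1$. By \eqref{eq:krein} and the scaling of the conformal radius,
\[
\hat\phi(1)=\frac{8^{\gamma^2/2}}\pi\int_{S_0}\log\frac{R(x;S_0)}{R(x;V)}\,dx=\frac{8^{\gamma^2/2}\log2}\pi .
\]
Hence $c(\xi)=c_\gamma$.

\medskip\noindent\textbf{Step (v): conditioning.}
Write $F^\Sigma=\sum_{S}F_S+\sum_{W\in\cW(S_0)}F^\Sigma_W$, where the first sum is over the squares of $\bigcup_n\cD_n$ that are contained in no Whitney square. All squares in these two sums belong to $\cL$. For $W\in\cW(S_0)$ we have $\cF_{S_0}\subset\cF_{B_W}$, and \eqref{eq:main} gives $|\E_g[F^\Sigma_W\mid\cF_{B_W}]|\le Ce^{C\omega_W}(\lambda a_W)^b$ for $b=b',b''$. This proves \eqref{eq:maincond}.
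\end{proof}

\section{The almost sure Weyl law}\label{S:as}

\subsection{Decomposition into centred terms}

Define the local functionals
\[
X=N_{S_0}-c_\gamma\lambda\mu(S_0),\qquad m=\E_g[X\mid\cF_{S_0}],\qquad\tX=X-m,
\]
\[
\eta=\tX-\sum_{S\in\cD_1}\tX_S=\xi-m+\sum_{S\in\cD_1}m_S .
\]
By \eqref{eq:tree} we have $X=\xi^\Sigma$. In particular $N_{S_0}\in\cC(1,1)$, by \eqref{eq:main} with $b=1$.

For the field on $D$, let $\cS_n=\bigcup_{W\in\cW(D)}\cD_n(W)$, and let $\cG_n$ be generated by the field outside the squares of $\cS_n$. Under $\PP_g$ we use the same notation with $\cS_n=\cD_n$. The $\sigma$-fields $\cG_n$ increase and together generate the field. Given $\cG_n$, the pairs of processes $(\eta_S,\tX_S)$, $S\in\cS_n$, are independent and centred. Put $H_n=\sum_{S\in\cS_n}\eta_S$.

\begin{lem}\label{L:eta}
\begin{enumerate}
\item[(i)] If $q<b<1$ and $1\le p\le3q/b$, then $m,\eta\in\cC^+(p,b)$.
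\item[(ii)] If $1<r\le3q$ and $2\le p<\zeta(r)$, then $\tX\in\cC(p,r/p)$.
\item[(iii)] There is a non-negative $\Theta\in\cC(1,1)$ such that $\Theta\pm\eta$ and $\Theta\pm\tX$ are non-decreasing in $\lambda$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Apply \eqref{eq:maincond} to $\xi$ with $b'<b<b''$, and take the norm $[\cdot]_{P,b}$. This gives
\[
[m]_{P,b}\le\E_g\Big[\sum_{S\in\cL}\big([\xi_S]_{P,b}+Ca_S^be^{C\omega_S}\big)\Bigm|\cF_{S_0}\Big].
\]
By Lemmas \ref{L:scale}(iii) and \ref{L:xi}, $m\in\cC^+(p,b)$. The same follows for $\eta$ by Lemma \ref{L:scale}(i).

(ii) We have $\tX=\sum_{k<n}H_k+\sum_{S\in\cD_n}\tX_S$. The last sum tends to $0$ in $L^1$. Indeed, $\sum_{S\in\cD_n}N_S\to0$ by dominated convergence, and $\E_g[\mu(S_0)\mid\cG_n]\to\mu(S_0)$. Next, $r/p\in(\frac12,1)$, so $\eta\in\cC(p,r/p)$. The Marcinkiewicz--Zygmund inequality, applied given $\cG_n$, and Minkowski's inequality yield
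\[
\|H_n(\lambda)\|_p\le C\Big(\sum_{S\in\cD_n}\|\eta_S(\lambda)\|_p^2\Big)^{1/2}\lesssim\lambda^{r/p}2^{n(1-\zeta(r)/p)} .
\]
This is summable in $n$.

(iii) Let $\Pi=N_{S_0}+c_\gamma\lambda\mu(S_0)$ and $\Pi'=\Pi+\E_g[\Pi\mid\cF_{S_0}]$. Take $\Theta=\Pi'+\sum_{S\in\cD_1}\Pi'_S$.
\end{proof}

We now return to the field on $D$. We have $\sum_{W\in\cW(D)}\ell_W^t<\infty$ for $t>d_D$. So by Lemma \ref{L:scale}(ii), if $F\in\cC(p,r/p)$ and $r>d_D/\alpha$, then
\begin{equation}\label{eq:level}
\sum_{S\in\cS_n}\E|F_S(\lambda)|^p\le C\lambda^r2^{n(2-\zeta(r))}.
\end{equation}
Since $d_D/\alpha<1$, this covers all $r$ near $1$. Let $V$ be the union of the Whitney squares of $D$, and define the boundary term
\[
\cB=N_D-N_V+\sum_{W\in\cW(D)}m_W .
\]
For every $n$,
\begin{equation}\label{eq:decomp}
X_D=\cB+\sum_{k<n}H_k+\sum_{S\in\cS_n}\tX_S .
\end{equation}
By \eqref{eq:level}, all the sums converge absolutely in $L^1$. By \eqref{eq:level} and Lemma \ref{L:eta}(ii), the last one tends to $0$ in $L^2$ as $n\to\infty$, locally uniformly in $\lambda$.

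\subsection{Removal of the boundary term}

For an integer $j\ge1$, write $\overline F(j)=\int_j^{j+1}F(\lambda)d\lambda$. H\"older's inequality gives
\begin{equation}\label{eq:window}
|\overline F(j)|\le(j+1)^{b+1/P}[F]_{P,b}.
\end{equation}
Since $N_D$ is monotone, for $j\ge2$ and $\lambda\in[j,j+1]$ we have
\begin{equation}\label{eq:sandwich}
\overline X_D(j-1)-2c_\gamma\mu(D)\le X_D(\lambda)\le\overline X_D(j+1)+2c_\gamma\mu(D).
\end{equation}

\begin{lem}\label{L:bdry}
Let $\max(q,d_D/\alpha)<b<1$. Then $\overline\cB(j)=O(j^b)$ almost surely, and $\E[1\wedge\lambda^{-b}|\cB(\lambda)|]\le C\lambda^{-\delta}$ for $\lambda\ge1$.
\end{lem}

\begin{proof}
Choose $\max(q,d_D/\alpha)<\beta<b'<b$, and $P$ with $b'+1/P<b$. Apply Proposition \ref{P:shift} to $V\subset D$. Each $W\in\cW(D)$ contains $O(2^n)$ squares of $\cW(V)$ of side $2^{-n}\ell_W$. By Lemmas \ref{L:scale}(ii) and \ref{L:xi},
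\[
\E M^\beta\le C\sum_W\sum_n\ell_W^{\alpha\beta}\,2^{n(1-\zeta(\beta))}(1+n+|\log\ell_W|)<\infty .
\]
So $[N_D-N_V]_{P,b'}\le CM^{b'}<\infty$. Also $\E\sum_W[m_W]_{P,b'}<\infty$ by \eqref{eq:level}. The first claim now follows from \eqref{eq:window}.

For the second claim, \eqref{eq:level} gives $\E\sum_W|m_W(\lambda)|\le C\lambda^{b'}$. Hence $\E N_V(\lambda)=c_\gamma\lambda\E\mu(D)+O(\lambda^{b'})$. By monotonicity,
\[
0\le(N_D-N_V)(\lambda)\le\int_\lambda^{\lambda+1}(N_D-N_V)+\big(N_V(\lambda+1)-N_V(\lambda)\big).
\]
The integral is at most $C\lambda^{b'+1/P}M^{b'}$, and the last bracket has mean $O(\lambda^{b'})$. As $\E M^\beta<\infty$, the claim follows.
\end{proof}

\subsection{Proof of Theorem \ref{T:as}}

We use an inequality of Bercu and Touati \cite{BT}. If the $y_i$ are independent and centred, with $\sum\E y_i^2<\infty$, then for $u,v>0$,
\begin{equation}\label{eq:BT}
\PP\Big(\Big|\sum y_i\Big|>u,\ \sum(y_i^2+\E y_i^2)\le v\Big)\le2e^{-u^2/2v}.
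\end{equation}
It follows from the bound $e^{x-x^2/2}\le1+x+x^2/2$ and Markov's inequality.

Fix $b\in(\frac12,\frac{3q}2)$ and $P\ge1$, and put $4\delta=\zeta(2b)-2>0$. Let $A_S=[\eta_S]_{P,b}$. By Lemma \ref{L:eta}(i) and \eqref{eq:level}, $\sum_{S\in\cS_n}\E A_S^2\le C2^{-4\delta n}$. So almost surely
\[
\sup_n\,2^{3\delta n}\sum_{S\in\cS_n}\big(A_S^2+\E[A_S^2\mid\cG_n]\big)<\infty .
\]
By \eqref{eq:window}, it follows that almost surely, for all large $j$ and all $n$,
\[
\sum_{S\in\cS_n}\big(\overline\eta_S(j)^2+\E[\overline\eta_S(j)^2\mid\cG_n]\big)\le j^{2b+3/P}2^{-3\delta n}.
\]
Apply \eqref{eq:BT} given $\cG_n$, with this value of $v$ and with $u=j^{b+2/P}2^{-\delta n}$. The resulting bound $2\exp(-j^{1/P}2^{\delta n}/2)$ is summable over $j$ and $n$. By the Borel--Cantelli lemma, almost surely,
\begin{equation}\label{eq:Hn}
|\overline H_n(j)|\le j^{b+2/P}2^{-\delta n}\qquad\text{for all large $j$ and all $n$.}
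\end{equation}
By \eqref{eq:decomp}, $\overline X_D=\overline\cB+\sum_n\overline H_n$. The exponent $b+2/P$ can be taken arbitrarily close to $1/2$. Lemma \ref{L:bdry} and \eqref{eq:sandwich} complete the proof. \qed

\section{Fluctuations}\label{S:fluct}

\subsection{Identifying the covariance}

Fix $r_1\in(1,3q]$ close to $1$ and $p_1\in(2,\zeta(r_1))$, such that $b_1=r_1/p_1$ lies in $(\frac12,1-q)$. For $t\ge0$ define
\begin{align*}
\chi^t(\lambda)&=\tX(\lambda)\tX(\lambda e^t)-(\tX-\eta)(\lambda)\,(\tX-\eta)(\lambda e^t)\\
&=\eta(\lambda)\tX(\lambda e^t)+(\tX-\eta)(\lambda)\,\eta(\lambda e^t).
\end{align*}
By Lemma \ref{L:eta}, $\tX\in\cC(p_1,b_1)$, and $\eta\in\cC(p_1,b)$ for all $b\in(q,b_1]$. Hence, uniformly in $t$,
\begin{equation}\label{eq:chi}
e^{-t}\chi^t\in\cC(p_1/2,b)\qquad\text{for all }b\in I=(b_1+q,2b_1).
\end{equation}
This interval contains $1$, so Lemma \ref{L:main} applies. Define
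\begin{equation}\label{eq:rho}
\rho(t)=\rho(-t)=e^{-t/2}c(\chi^t),\qquad\sigma_\gamma^2=\rho(0).
\end{equation}

\begin{lem}\label{L:cov}
For every $r<1$ close enough to $1$, the local functional
\begin{equation}\label{eq:cov}
e^{-t}\,\E_g\big[\tX(\lambda)\tX(\lambda e^t)-e^{t/2}\rho(t)\lambda\mu(S_0)\bigm|\cF_{S_0}\big]
\end{equation}
belongs to $\cC(1,r)$, uniformly in $t\ge0$. The function $\rho$ is the covariance of a continuous centred stationary Gaussian process $\Xi$, and $\rho(t)\to0$ as $t\to\infty$.
\end{lem}

\begin{proof}
The functional $\tX-\eta=\sum_{S\in\cD_1}\tX_S$ is a sum of terms that are independent and centred given $\cG_1$. Iterating, we see that $\tX(\lambda)\tX(\lambda e^t)$ has the same conditional expectation given $\cF_{S_0}$ as
\[
\sum_{k<n}\sum_{S\in\cD_k}\chi^t_S(\lambda)+\sum_{S\in\cD_n}\tX_S(\lambda)\tX_S(\lambda e^t).
\]
The last sum tends to $0$ in $L^1$, by Lemma \ref{L:eta}(ii) with $p=2$ and Lemma \ref{L:scale}(i). So \eqref{eq:cov} equals $\E_g[(e^{-t}\chi^t)^\Sigma\mid\cF_{S_0}]$. The first claim follows from \eqref{eq:maincond} and Lemma \ref{L:scale}(iii). It exhibits $\rho$ as a limit of covariances, so $\rho$ is positive semi-definite.

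From now on we work under $\PP_*$. Let $t\le1$ and $F\in\{\eta,\tX\}$. By Lemmas \ref{L:eta}(iii) and \ref{L:avg}, the increment $F(\lambda e^t)-F(\lambda)$ has $L^1$ norm at most $Ct\lambda$. Its $L^{p_1}$ norm is at most $C\lambda^{b_1}$. Interpolating to $L^2$ and using the Cauchy--Schwarz inequality, we get
\[
\E_*|\chi^t(\lambda)-\chi^0(\lambda)|\le Ct^\delta(\lambda^{2b_1}+\lambda^2).
\]
In the integral defining $c(\chi^t)-c(\chi^0)$, use this bound for $\lambda\le t^{-\delta/2}$, and use \eqref{eq:chi} with some $b<1$ for larger $\lambda$. This bounds $\rho(0)-\rho(t)$ by a constant times a positive power of $t$. By Kolmogorov's criterion, $\Xi$ has a continuous version.

Finally, put $x(s)=e^{-s/2}\tX(e^s)$ and $y(s)=e^{-s/2}\eta(e^s)$. Then $\rho(t)$ is a constant multiple of
\[
\int_\R\E_*\big[y(s)\big(x(s+t)+x(s-t)-y(s-t)\big)\big]ds .
\]
By Lemma \ref{L:eta}, $\|y(s)\|_2\le Ce^{-\delta|s|}$ and $\|x(s)\|_2\le Ce^{\delta s}$. By the first claim, $\|x(s)\|_2$ is also bounded as $s\to\infty$. For fixed $n$,
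\[
\E_*[x(s)\mid\cG_n]=e^{-s/2}\sum_{k<n}\E_*[H_k(e^s)\mid\cG_n]\longrightarrow0\quad\text{in $L^2$ as }s\to\infty .
\]
Hence $x(s)\to0$ weakly in $L^2$. Dominated convergence now gives $\rho(t)\to0$.
\end{proof}

\subsection{Positivity of the variance}

The reason for positivity is that a bounded mass, placed on a set of small capacity, has a large effect on the spectrum.

\begin{prop}\label{P:pos}
We have $\sigma_\gamma>0$.
\end{prop}

\begin{proof}
Let $f(x)=\log(1+x)-x/(1+x)$, so that $f'(x)=x/(1+x)^2$. For an admissible measure $\nu$ on $S_0$, let $\cT(\nu)=\sum_jf(\tau_j)$, where the $\tau_j$ are the eigenvalues of the kernel $G_{S_0}/\pi$ on $L^2(\nu)$. Put
\[
Q(\lambda)=\cT(\lambda\mu|_{S_0})-c_\gamma\lambda\mu(S_0)=\int_0^\infty X(\lambda/x)f'(x)\,dx .
\]
We work under $\PP_*$. Suppose that $\sigma_\gamma=0$. By Lemmas \ref{L:cov} and \ref{L:eta}(i), there is $r<1$ such that $\E_*X(\lambda)^2\le C\lambda^r$ for all $\lambda>0$. Minkowski's inequality gives $\E_*Q(\lambda)^2\le C\lambda^r$. We shall contradict this by showing that $\operatorname{Var}Q(\lambda)\ge c\lambda/\sqrt{\log\lambda}$ along a sequence.

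\medskip\noindent\textbf{Step (i): a deterministic inequality.}
Let $\nu,\nu'$ be admissible, and let $u\in C_c^\infty(S_0)$ equal $1$ on the support of $\nu'\neq0$. We claim that
\begin{equation}\label{eq:gain}
\cT(\nu+\nu')-\cT(\nu)\ge\log\Big(1+\frac{\nu'(S_0)}{\cE(u)+\int u^2d\nu}\Big)-1 .
\end{equation}
By the min-max principle and monotone convergence, it suffices to prove this in a finite-dimensional subspace of $C_c^\infty(S_0)$ containing $u$, with inner product $\cE$. Let $A$ represent the form $\int w^2d\nu$, and let $v$ represent the linear form $w\mapsto\nu'(S_0)^{-1/2}\int w\,d\nu'$. By the Cauchy--Schwarz inequality, $\int w^2d\nu'\ge\langle v,w\rangle^2$. As $f$ is increasing, the left side of \eqref{eq:gain} is at least $\operatorname{tr}f(A+v\otimes v)-\operatorname{tr}f(A)$. By interlacing, the trace of $x/(1+x)$ changes by at most $1$. The trace of $\log(1+x)$ changes by
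\[
\log\big(1+\langle v,(1+A)^{-1}v\rangle\big)\ge\log\Big(1+\frac{\langle v,u\rangle^2}{\langle u,(1+A)u\rangle}\Big).
\]
This proves \eqref{eq:gain}.

\medskip\noindent\textbf{Step (ii): good squares.}
Fix $\eps\in(0,1)$ with $\log(1+\frac1{2\eps})\ge2+3c_\gamma$. Points have zero capacity, so there is $u\in C_c^\infty(S_0)$ with $0\le u\le1$, $\cE(u)\le\eps$ and $u=1$ near $0$. Choose a smooth $\varphi$ supported in $\{u=1\}$, with $0\le\varphi\le1$ and $\varphi=1$ on some disc $O$. Let $u_S,\varphi_S,O_S$ be the rescaled copies in $S\in\cD_n$. The $\varphi_S$ are orthogonal for $\cE$ and have equal energy. Projecting on them gives
\[
h=h'+\sum_{S\in\cD_n}Z_S\varphi_S,
\]
where the $Z_S$ are i.i.d.\ Gaussian, independent of $h'$, with a variance that does not depend on $n$.

Let $\lambda=2^{n(2-\gamma^2/2)}$. By \eqref{eq:exact}, the pair $(\lambda\mu_{h'}(O_S),\lambda\mu_{h'}(S))$ has the law of a fixed pair of positive random variables multiplied by the independent factor
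\[
\exp\big(\gamma\sqrt{n\log2}\,Z-\gamma^2n\log2\big).
\]
This factor lies in any fixed interval of $(0,\infty)$ with probability at least $cn^{-1/2}2^{-n\gamma^2/2}$. Call $S$ \emph{good} if $\lambda\mu_{h'}(S)\le\eps$ and $\lambda\mu_{h'}(O_S)\ge\eps'$. For a small enough fixed $\eps'>0$, the expected number of good squares is therefore at least $c\lambda/\sqrt n$.

\medskip\noindent\textbf{Step (iii): each good square contributes.}
For a good $S$, let $a(z)=\lambda\int_Se^{\gamma z\varphi_S}d\mu_{h'}$. Then $a(0)\le\eps$, $a(z)\ge\eps'e^{\gamma z}$ and $0\le a'\le\gamma a$. So $\{2\le a\le3\}$ is an interval of length at least $c$ inside $(0,C]$. Move $Z_S$ from any point of $(-\infty,0]$ to any point of this interval. This adds to $\lambda\mu$ a measure of mass between $1$ and $3$, supported in $\{u_S=1\}$. By \eqref{eq:gain} and the choice of $\eps$, it increases $Q(\lambda)$ by at least $1$, whatever the other coordinates are.

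So, given $h'$, the variable $\E_*[Q(\lambda)\mid h',Z_S]$ has variance at least $c$. The variance of a function of independent variables is at least the sum of the variances of its projections on single coordinates (as used, for instance, in \cite{WA}). Thus $\operatorname{Var}Q(\lambda)\ge c\lambda/\sqrt n$, which is the required contradiction.
\end{proof}

\subsection{Gaussian approximation}

For the rest of the paper we assume that $d_D<1+\gamma^2/4=\alpha/2$. Then Lemma \ref{L:bdry} holds with some $b<1/2$. Put $\cX(s)=e^{-s/2}X_D(e^s)$, and take $\Xi$ independent of $h$. Fix $a$ with $\gamma^2/4<a\zeta'(1)<1$, and let
\[
n(s)=\lfloor as/\log2\rfloor,\qquad\mu_s=\E[\mu(D)\mid\cG_{n(s)}].
\]
Then $\mu_s\to\mu(D)$ almost surely and in $L^1$.

\begin{lem}\label{L:gauss}
There is $\delta_0>0$ with the following property. Let $s\ge1$ and $t_1,\dots,t_L\in[0,T]$. Let $\Phi$ be a $\cG_{n(s)}$-measurable random function on $\R^L$ whose partial derivatives of orders $0$ to $3$ are bounded by a constant $K$. Then
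\[
\big|\E\Phi\big((\cX(s+t_i))_i\big)-\E\Phi\big((\sqrt{\mu_s}\,\Xi(t_i))_i\big)\big|\le CKL^3e^{T-\delta_0s},
\]
where $C$ depends only on $\gamma$ and $D$.
\end{lem}

\begin{proof}
Write $n=n(s)$, $\Lambda_i=e^{s+t_i}$ and $\vartheta(r)=r+a(2-\zeta(r))$. For $\lambda=e^s$, the right side of \eqref{eq:level} is $O(e^{s\vartheta(r)})$. We have $\vartheta(1)=1$ and $0<\vartheta'(1)<\zeta'(1)/2$. So we can choose $r<1<r'$ close to $1$, and $p\in(2,3)$, such that
\[
\vartheta(r)<1,\qquad2\vartheta(r')<p<\zeta(r').
\]
For $S\in\cS_n$, let $v_{S,i}=\Lambda_i^{-1/2}\tX_S(\Lambda_i)$. Given $\cG_n$, the vectors $v_S$ are independent and centred. We need three estimates.

First, $\eta\in\cC(2,r/2)$, so \eqref{eq:level} gives $\Lambda_i^{-1/2}\sum_{k<n}\|H_k(\Lambda_i)\|_2\le Ce^{s(\vartheta(r)-1)/2}$. With \eqref{eq:decomp} and Lemma \ref{L:bdry}, this yields
\[
\E\Big[1\wedge\Big|\cX(s+t_i)-\sum_Sv_{S,i}\Big|\Big]\le Ce^{-\delta s}.
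\]
Second, by Lemma \ref{L:eta}(ii) and \eqref{eq:level},
\[
\sum_S\E|v_{S,i}|^p\le Ce^{T+s(\vartheta(r')-p/2)} .
\]
Third, by Lemma \ref{L:cov} and \eqref{eq:level},
\[
\E\Big|\sum_S\E[v_{S,i}v_{S,j}\mid\cG_n]-\mu_s\rho(t_i-t_j)\Big|\le Ce^{T+s(\vartheta(r)-1)} .
\]

The first estimate lets us replace $(\cX(s+t_i))_i$ by $\sum_Sv_S$. Now condition on $\cG_n$ and use Lindeberg's method: replace the $v_S$ one at a time by Gaussian vectors with the same conditional covariance. The second order Taylor remainder of $\Phi$ for an increment $v$ is at most $CK(\sum_i|v_i|)^p$, so the second estimate controls the total error. Finally, by Gaussian interpolation, changing the covariance matrix of a Gaussian vector changes the mean of $\Phi$ by at most $K$ times the sum of the absolute changes of the entries. The third estimate controls this error.
\end{proof}

\subsection{Oscillation on short intervals}

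\begin{lem}\label{L:osc}
For every $\kappa\in(0,1)$, almost surely $\sup_{0\le t\le e^{-\kappa s}}|\cX(s+t)-\cX(s)|\to0$ as $s\to\infty$.
\end{lem}

\begin{proof}
Since $\kappa$ is arbitrary, by \eqref{eq:sandwich} and Theorem \ref{T:as} it suffices to show that
\[
\overline X_D(j')-\overline X_D(j)=o(\sqrt j)\quad\text{uniformly over integers }j\le j'\le j+j^{1-\kappa}.
\]
Recall that $\overline X_D=\overline\cB+\sum_n\overline H_n$. Lemma \ref{L:bdry} handles $\overline\cB$. The bound \eqref{eq:Hn} handles the levels $n>C\log j$, for a large enough $C$. So let $n\le C\log j$. For $S\in\cS_n$, put
\[
y_S=\overline\eta_S(j')-\overline\eta_S(j),\qquad L=j^{\kappa/2},\qquad z_S=1\wedge\frac{\Theta_S(j+2j^{1-\kappa})-\Theta_S(j)}L .
\]
Fix $b\in(q,\frac12)$, $p=1/b$, and $P$ with $p/P<(p-2)\kappa/4$. Separate the cases $|y_S|\le L$ and $|y_S|>L$. By Lemma \ref{L:eta}(iii) and \eqref{eq:window},
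\begin{equation}\label{eq:ys}
y_S^2\le L^2z_S+L^{2-p}|y_S|^p\le j^\kappa z_S+Cj^{1-(p-2)\kappa/4}[\eta_S]_{P,b}^p .
\end{equation}
By Lemma \ref{L:avg}, $\E[z_S\mid\cF_{B_S}]\le Cj^{1-3\kappa/2}a_Se^{C\omega_S}$.

Two discs $B_S$, $S\in\cS_n$, that intersect have comparable radii. So $\cS_n$ splits into a bounded number $C_0$ of classes, in each of which the discs are disjoint. Given the field outside the discs of one class, the $z_S$ of that class are independent. Since $e^z\le1+2z$ on $[0,1]$, convexity of the exponential shows that
\[
U_{n,j}=\frac1{C_0}\sum_{S\in\cS_n}\big(z_S-2\E[z_S\mid\cF_{B_S}]\big)\qquad\text{satisfies}\qquad\E e^{U_{n,j}}\le1 .
\]
By Jensen's inequality, the same holds for $\E[U_{n,j}\mid\cG_n]$. So almost surely both variables are at most $3\log j$, for all large $j$ and all $n\le C\log j$.

Let $\Omega_n=\sum_{S\in\cS_n}(a_Se^{C\omega_S}+[\eta_S]_{P,b}^p)$. By Lemma \ref{L:scale}(ii) and \eqref{eq:level} with $r=1$, we have $\E\Omega_n\le C$. Hence $\Omega_n+\E[\Omega_n\mid\cG_n]=O(1+n^2)$ almost surely. Summing \eqref{eq:ys} gives, for some $\delta>0$,
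\[
\sum_Sy_S^2\le Cj^{1-4\delta}\Omega_n+C_0j^\kappa U_{n,j}.
\]
We may assume that $\kappa<1-4\delta$. Then almost surely $\sum_S(y_S^2+\E[y_S^2\mid\cG_n])\le j^{1-3\delta}$ for all large $j$ and all the $j',n$ considered. Apply \eqref{eq:BT} given $\cG_n$, with $u=j^{1/2-\delta}$. The resulting bounds are summable over $j,j',n$. So eventually $|\overline H_n(j')-\overline H_n(j)|\le j^{1/2-\delta}$, and it remains only to sum over $n\le C\log j$.
\end{proof}

\subsection{Proof of Theorems \ref{T:clt} and \ref{T:lil}}

Fix $\kappa=\min(1,\delta_0)/7$. Let $\psi:\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$.

\begin{proof}[Proof of Theorem \ref{T:clt}]
The process $\Xi$ is given by Lemma \ref{L:cov}, and $\sigma_\gamma>0$ by Proposition \ref{P:pos}. Apply Lemma \ref{L:gauss} to a fixed test function multiplied by a bounded $\cG_k$-measurable variable. Since $k$ is arbitrary and $\mu_s\to\mu(D)$, the finite-dimensional distributions converge jointly with $h$.

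For tightness, let $(t_i)$ be a grid of mesh $e^{-\kappa(s+T)}$ in $[0,T]$, so that $L=O(e^{\kappa s})$. For $\eps,\tau>0$, take
\[
\Phi(x)=\prod_{|t_i-t_j|\le\tau}\psi\big((x_i-x_j)/\eps-1\big),
\]
for which $K=O(L^3)$. The error in Lemma \ref{L:gauss} tends to $0$. Hence
\[
\limsup_{s\to\infty}\PP\Big(\max_{|t_i-t_j|\le\tau}|\cX(s+t_i)-\cX(s+t_j)|\ge2\eps\Big)\le\PP\Big(\sqrt{\mu(D)}\sup_{\substack{t,t'\in[0,T]\\|t-t'|\le\tau}}|\Xi(t)-\Xi(t')|\ge\eps\Big).
\]
The right side tends to $0$ with $\tau$. Lemma \ref{L:osc} controls $\cX$ between grid points, and tightness follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:lil}]
We show that $\limsup_{s\to\infty}\cX(s)/\sqrt{2\log s}=\sigma_\gamma\sqrt{\mu(D)}$. The same argument applies to $-\cX$. Let $s$ run through the integers, and fix $\eps\in(0,1)$. We use Lemma \ref{L:gauss} with $\Phi(x)=\prod_i\psi(x_i-u)$, where $u$ is $\cG_{n(s)}$-measurable. For this function $K$ is an absolute constant.

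For the upper bound, take a grid of mesh $e^{-\kappa(s+1)}$ in $[0,1]$, and $u=(1+\eps)\sigma_\gamma\sqrt{2\mu_s\log s}$. Then
\[
\PP\big(\max_i\cX(s+t_i)\ge u+1\big)\le\PP\Big(\sup_{[0,1]}\Xi>(1+\eps)\sigma_\gamma\sqrt{2\log s}\Big)+Ce^{(3\kappa-\delta_0)s}.
\]
By the Borell--TIS inequality, the right side is $O(s^{-1-\eps})$. The Borel--Cantelli lemma and Lemma \ref{L:osc} give the upper bound.

For the lower bound, use Lemma \ref{L:cov} to choose $T_0$ such that $\rho(t)\le\eps\sigma_\gamma^2$ for $t\ge T_0$. Let $t_i=iT_0$ for $1\le i\le L=\lfloor\kappa s/T_0\rfloor$. By Slepian's lemma, $\max_i\Xi(t_i)$ stochastically dominates $\sigma_\gamma(\sqrt\eps\,Z_0+\sqrt{1-\eps}\max_{1\le i\le L}Z_i)$, where the $Z_i$ are independent standard Gaussians. So it exceeds $(1-\eps)\sigma_\gamma\sqrt{2\log s}$ with probability tending to $1$. Take $T=\kappa s$ and $u=(1-\eps)\sigma_\gamma\sqrt{2\mu_s\log s}-1$. Lemma \ref{L:gauss} gives
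\[
\PP\big(\max_i\cX(s+t_i)>u\big)\longrightarrow1 .
\]
Hence almost surely this event occurs for infinitely many $s$. Since $\log(s+t_i)\sim\log s$ and $\mu_s\to\mu(D)$, letting $\eps\to0$ completes the proof.
\end{proof}

\end{document}
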